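\documentclass[a4paper]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\title{Non-compact extended TQFTs and exotic smooth structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{ThmA}{Theorem \ref{Thm_Stable}}
\newtheorem*{ThmB}{Theorem \ref{Thm_Structure}}
\newtheorem*{ThmC}{Theorem \ref{Thm_Compact}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\D{\mathbb{D}}
\newcommand\kk{\Bbbk}
\newcommand\one{\mathbf{1}}
\newcommand\ZZ{\mathcal{Z}}
\newcommand\EE{\mathcal{E}}
\newcommand\DD{\mathcal{D}}
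\newcommand\TT{\mathcal{T}}
\newcommand\act{\triangleright}
\newcommand\Cob{\mathbf{Cob}}
\newcommand\Prl{\mathrm{Pr}}
\newcommand\Bimod{\mathrm{Bimod}}
\newcommand\Vect{\mathrm{Vect}}
\newcommand\sVect{\mathrm{sVect}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\FPdim}{FPdim}
\DeclareMathOperator{\id}{id}

\begin{document}
\maketitle

\begin{abstract}
We prove that connected sum with $S^a\times S^b$, for $a,b\geq 2$, acts invertibly in every once-extended TQFT with values in linear categories. The theory may be non-compact, and we assume neither finiteness nor semisimplicity. Consequently, no such theory detects exotic smooth structures on oriented 4-manifolds. The same holds for connective dg categories over any commutative ring.

For theories valued in categories and bimodules over an algebraically closed field, we also describe the categories that occur above dimension three: they consist of projective representations of finite groups. In characteristic zero, a non-compact theory whose state space on the sphere is finite-dimensional is semisimple and extends to all cobordisms.
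\end{abstract}

\tableofcontents

\section{Introduction}
The axioms of Topological Quantum Field Theory (TQFT) were motivated in part by Donaldson's invariants. A long-standing goal of quantum topology is to construct, from algebraic data, a 4-dimensional theory which is similarly sensitive to smooth structures. Most algebraic constructions produce a once-extended theory, that is, a symmetric monoidal 2-functor
$$\ZZ:\Cob_{n+1+1}\to \mathcal C$$
on the bicategory of closed $n$-manifolds, cobordisms, and $(n+2)$-cobordisms with corners, where $\mathcal C$ is a bicategory of linear categories.

There is a known obstruction. By an observation of Tillmann \cite{Til}, developed in \cite[App. A]{BDSV} and \cite{Ste}, the categories assigned by such a theory are semisimple. Reutter \cite{Reu} deduced that in dimension 4 the theory is invertible on $S^2\times S^2$, and so cannot separate homeomorphic oriented manifolds. Reutter and Schommer-Pries \cite{RSP} obtained the analogous stability for semisimple theories in higher even dimensions.

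The standard way around Tillmann's argument is to give up either the 0-handle or the top handle. The resulting theories are called non-compact. In dimension 3 this is very successful, and gives access to all non-semisimple modular categories, see e.g. \cite{DR}. In dimension 4, Costantino, Geer, Ha\"ioun and Patureau-Mirand \cite{CGHP} constructed possibly non-compact TQFTs from non-semisimple ribbon categories. Ha\"ioun \cite{Hai24} then gave a general method for building once-extended theories, compact or not, from their values on handles, and used it in \cite{Hai25} to extend those of \cite{CGHP}. Non-compact theories escape Reutter's theorem. Their categories need not be semisimple, and their state spaces need not be finite-dimensional.

This leaves two questions. Can a non-compact once-extended theory detect exotic smooth structures? And how far from semisimple can it be, above dimension 3? We answer both for theories with values in linear categories, however they are constructed.

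\subsection{Results}
We discard \emph{both} extreme handles. A \textbf{two-sided} theory is only defined on those $(n+2)$-cobordisms all of whose components have non-empty incoming and outgoing boundary. Every compact or non-compact theory restricts to a two-sided one. We denote by $\Prl_\kk$ the bicategory of locally presentable linear categories over a field $\kk$, and by $\Bimod_\kk\subseteq\Prl_\kk$ that of small linear categories and bimodules.

\begin{ThmA}
Let $\ZZ$ be a two-sided $(n+1+1)$-TQFT with values in $\Prl_\kk$, for any field $\kk$, and let $a,b\geq2$ with $a+b=n+2$. Then $\ZZ(\id_M\#(S^a\times S^b))$ is invertible for every 1-morphism $M$, whichever component carries the connected sum.
\end{ThmA}

Hence $\ZZ$ is an invariant of stable diffeomorphism. In dimension 4 it does not distinguish homeomorphic compact oriented manifolds, with or without boundary and with any fundamental group (Corollary \ref{Cor_Exotic}). The conclusion persists over any commutative ring, and for dg categories and bimodules concentrated in non-negative homological degrees (Corollary \ref{Cor_Derived}). This last setting is that of derived skein theories built on ordinary linear categories. So passing to integral forms, deforming, or deriving such a construction does not help.

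Our second result says that finite groups are the only source of non-semisimplicity. For a finite group $G$ and a central element $z$ with $z^2=1$, let $\Rep(G,z)$ be the category of all representations of $G$, with the symmetry twisted by the parity $z$. In characteristic 2 we take $z=1$.

\begin{ThmB}
Let $\ZZ$ be a two-sided $(n+1+1)$-TQFT with values in $\Bimod_\kk$, where $n\geq2$ and $\kk$ is algebraically closed. There are finite groups $(G_i)_{i\in\Lambda}$ and a symmetric monoidal equivalence
$$\ZZ(S^n)\simeq\bigoplus_{i\in\Lambda}\Rep(G_i,z_i).$$
For every connected $\Sigma$, the category $\ZZ(\Sigma)$ is a direct sum of categories of modules over twisted group algebras of subgroups of the $G_i$. In particular, in characteristic zero every $\ZZ(\Sigma)$ is semisimple.
\end{ThmB}

Combined with the presentation of \cite{Hai24}, this tells us exactly when the missing handles can be restored.

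\begin{ThmC}
A theory $\ZZ$ as in Theorem \ref{Thm_Structure} extends to $\Cob_{n+1+1}$ if and only if $\Lambda$ is finite and every $|G_i|$ is invertible in $\kk$. The extension is then unique. In characteristic zero, it exists if and only if $\ZZ(S^{n+1})$ is finite-dimensional.
\end{ThmC}

The proof of Theorem \ref{Thm_Stable} cannot start from semisimplicity, as that of \cite{Reu} does, since semisimplicity may fail. We use instead the action of $\ZZ(S^n)$ on $\ZZ(\Sigma)$. An adjunction which survives in the two-sided setting forces this action to behave like an exact module category in the sense of Etingof and Ostrik \cite{EO}. This excludes square-zero endomorphisms of the identity functor that commute with the action. If $S^a\times S^b$ did not act invertibly, surgery would produce such an endomorphism on a suitable object.

We do not treat unbounded or periodic dg categories, which is where an extended Floer theory is expected to live, see \cite{Ye}. Floer-theoretic cobordism maps are killed by connected sum with $S^2\times S^2$, so our results show that none of the targets above can accommodate them. Also outside our scope are non-extended theories, invariants defined only on 2-handlebodies \cite{BD}, and skein lasagna modules \cite{RW}, which assign vector spaces to 4-manifolds. Orientability matters too: a state sum detecting a non-orientable exotic pair is given in \cite{Hoh}.

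\subsection{Outline}
In Section \ref{Sec_Cob} we define two-sided theories and recall the adjunctions and monoidal structures they carry.

In Section \ref{Sec_Main} we introduce stabilization and state the main results.

In Section \ref{Sec_Stable} we prove Theorem \ref{Thm_Stable} and draw its consequences for 4-manifolds.

In Section \ref{Sec_Sphere} we show that $\ZZ(S^n)$ is a sum of finite symmetric tensor categories. Theorem \ref{Thm_Stable} implies that their Tannakian fundamental groups are \'etale, which gives Theorem \ref{Thm_Structure}.

In Section \ref{Sec_Compact} we prove Theorem \ref{Thm_Compact}.

\section{The two-sided cobordism bicategory}\label{Sec_Cob}
Throughout, $n\geq 2$. Manifolds are smooth, compact and oriented, and connected manifolds are non-empty. We use the bicategory $\Cob_{n+1+1}$ of \cite[Section 2]{Hai24}. Vertical and horizontal composition of 2-morphisms are written $\circ$ and $\circ_h$. A diffeomorphism $d:M\to M'$ of 1-morphisms gives a 2-morphism $W_d$, which we call a \textbf{cylinder}. We leave collars and coherence isomorphisms implicit.

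\begin{definition}
A 1-morphism or 2-morphism is \textbf{two-sided} if each of its connected components meets both its source and its target. We denote by $\Cob^{\partial}_{n+1+1}$ the symmetric monoidal sub-bicategory with all objects, \emph{all} 1-morphisms, and the two-sided 2-morphisms. A \textbf{two-sided $(n+1+1)$-TQFT} is a symmetric monoidal 2-functor out of $\Cob^{\partial}_{n+1+1}$.
\end{definition}

This bicategory contains all cylinders and all handle attachments of index $1,\dots,n+1$.

There are two reflections. Reversing the orientation of $M:\Sigma\to\Sigma'$ gives $\overline M:\Sigma'\to\Sigma$. Turning $W:M\Rightarrow M'$ upside down and reversing its orientation gives $W^\dagger:M'\Rightarrow M$. The operation $\dagger$ reverses vertical composition, preserves horizontal composition and disjoint union, and satisfies $W_d^\dagger=W_d^{-1}$.

\begin{remark}
Non-compact theories appear in the literature with either the incoming or the outgoing boundary required to be non-empty, and with values in a bicategory $\mathcal C$ or in one of its opposites. The two reflections identify $\Cob^\partial_{n+1+1}$ with its opposites. So in all cases we obtain a two-sided theory with values in $\mathcal C$.
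\end{remark}

The following adjunctions are standard, compare \cite[Section 3.4]{Lur}. We need their explicit form.

\begin{lemma}\label{Lem_Adj}
Every $M:\Sigma\to\Sigma'$ is left adjoint to $\overline M$ in $\Cob_{n+1+1}$, with unit $\eta_M$ and counit $\varepsilon_M$ satisfying the following.
\begin{enumerate}
\item[(1)] We have $\eta_{\overline M}=\varepsilon_M^\dagger$ and $\varepsilon_{\overline M}=\eta_M^\dagger$.
\item[(2)] If $M$ is two-sided, so are $\eta_M$ and $\varepsilon_M$.
\item[(3)] Suppose $M$ is obtained from $\Sigma\times[0,1]$ by attaching one $j$-handle. Then $\eta_M$ is a $j$-handle attachment whose belt sphere is the double of the cocore, and $\varepsilon_M$ is a $(j+1)$-handle attachment along the double of the core.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\gamma$ be a properly embedded arc in a square, with endpoints on the horizontal sides. It cuts the square into two regions $R$ and $R'$. Gluing
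$$(\Sigma\times R)\cup (M\times\gamma)\cup(\Sigma'\times R')$$
gives a 2-morphism which only depends on the isotopy class of $\gamma$. A vertical arc gives $\id_M$. Define $\eta_M$ by a cup with outer region $R$, and $\varepsilon_M$ by a cap with outer region $R'$. Straightening a zigzag proves the triangle identities, and reflecting the square proves (1).

The components of $\eta_M$ correspond to those of $M$. They all meet the target, and they meet the source exactly when the corresponding component of $M$ meets $\Sigma$. Together with (1), this proves (2).

In (3), the product of the handle with $\gamma$ is an $(n+2)$-dimensional $j$-handle with the stated belt sphere. The claim on $\varepsilon_M=\eta_{\overline M}^\dagger$ follows by applying this to $\overline M$.
\end{proof}

\begin{definition}
Let $\kk$ be a field. The bicategory $\Prl_\kk$ consists of locally presentable $\kk$-linear categories, cocontinuous linear functors and natural transformations. It is symmetric monoidal for the Kelly product $\boxtimes$, with unit $\Vect$.

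The full sub-bicategory $\Bimod_\kk$ consists of the categories of linear presheaves on small linear categories. Equivalently, it is the bicategory of small linear categories, bimodules and bimodule maps.
\end{definition}

Algebras and bimodules, and finite linear categories and right exact functors, form sub-bicategories of $\Bimod_\kk$.

Let $\ZZ$ be a two-sided theory with values in $\Prl_\kk$. We will use three general facts.

First, $\ZZ(\Sigma)$ is dualizable with dual $\ZZ(\overline\Sigma)$, as this duality only involves cylinders. Stefanich \cite{Ste} proves that every dualizable object of $\Prl_\kk$ is a Grothendieck abelian category. We only need that $\ZZ(\Sigma)$ is abelian, which is obvious in $\Bimod_\kk$.

Second, if $M$ is two-sided, then by Lemma \ref{Lem_Adj} the cocontinuous functor $\ZZ(\overline M)$ is both left and right adjoint to $\ZZ(M)$. In particular, $\ZZ(M)$ is exact and preserves compact projective objects.

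Third, the category
$$\EE:=\ZZ(S^n)$$
is symmetric monoidal. Its product $\otimes$ comes from the pair of pants $\Pi:S^n\sqcup S^n\to S^n$, which is $\D^{n+1}$ with two balls removed, and its unit $\one$ comes from $\D^{n+1}:\emptyset\to S^n$. The constraints come from motions of balls. They are coherent because ordered configuration spaces of $\mathbb R^{n+1}$ are simply connected for $n\geq2$. In the same way, for connected $\Sigma$, removing a ball from $\Sigma\times[0,1]$ gives $\Pi_\Sigma:S^n\sqcup\Sigma\to\Sigma$, which makes $\ZZ(\Sigma)$ an $\EE$-module category. We denote this action by $\act$.

\section{Stabilization and main results}\label{Sec_Main}
\subsection{Surgery on 2-morphisms}
Let $a+b=n+2$. Given an embedding of $S^{a-1}\times\D^{b+1}$ in the interior of a 2-morphism $W$, away from the collars, we may replace its image by $\D^a\times S^b$. The result is a 2-morphism with the same source and target, which only depends on the isotopy class of the embedding. Similarly, for a closed connected $(n+2)$-manifold $N$, the connected sum $W\#N$ only depends on the component of $W$ on which it is performed. Both operations are local, so they commute with composition by other 2-morphisms.

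\begin{definition}
Fix $a,b\geq 2$ with $a+b=n+2$. For connected $\Sigma$, the \textbf{stabilization operator} is the natural endomorphism
$$\sigma:=\ZZ\big(\id_{\id_\Sigma}\#(S^a\times S^b)\big)$$
of the identity functor of $\ZZ(\Sigma)$. We write $\sigma_X$ for its component at $X$.
\end{definition}

If $M:\Sigma\to\Sigma'$ is a connected cobordism between connected manifolds, we can slide the summand from one end of $M$ to the other. Hence
\begin{equation}\label{Eq_Slide}
\sigma_{\ZZ(M)(X)}=\ZZ(M)(\sigma_X).
\end{equation}

\subsection{Main results}
\begin{theorem}\label{Thm_Stable}
Let $\ZZ$ be a two-sided $(n+1+1)$-TQFT with values in $\Prl_\kk$, for any field $\kk$, and let $a,b\geq2$ with $a+b=n+2$. Then $\ZZ(\id_M\#(S^a\times S^b))$ is invertible for every 1-morphism $M$, whichever component carries the connected sum.
\end{theorem}

\begin{theorem}\label{Thm_Structure}
Let $\ZZ$ be a two-sided $(n+1+1)$-TQFT with values in $\Bimod_\kk$, where $n\geq2$ and $\kk$ is algebraically closed. There are finite groups $(G_i)_{i\in\Lambda}$ and a symmetric monoidal equivalence
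$$\ZZ(S^n)\simeq\bigoplus_{i\in\Lambda}\Rep(G_i,z_i).$$
For every connected $\Sigma$, the category $\ZZ(\Sigma)$ is a direct sum of categories of modules over twisted group algebras of subgroups of the $G_i$. In particular, in characteristic zero every $\ZZ(\Sigma)$ is semisimple.
\end{theorem}

We prove them in Sections \ref{Sec_Stable} and \ref{Sec_Sphere} respectively.

\section{Invertibility of stabilization}\label{Sec_Stable}
Let $\ZZ$ be a two-sided theory with values in $\Prl_\kk$.

\subsection{A lifting property}
In an exact module category, acting by a projective object splits every epimorphism \cite{EO}. Our categories may have no projectives, but a version of this property holds.

\begin{lemma}\label{Lem_Lift}
Let $\Sigma$ be connected and $\DD=\ZZ(\Sigma)$. There is an epimorphism $f:A\to\one$ in $\EE$ such that, for every epimorphism $p:X\to Y$ in $\DD$, the map $f\act Y:A\act Y\to Y$ factors through $p$.
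\end{lemma}
\begin{proof}
Let $\DD'=\ZZ(\overline\Sigma)$, and let $\langle-,-\rangle:\DD'\boxtimes\DD\to\Vect$ be the image of the bent cylinder $\mathrm{ev}:\overline\Sigma\sqcup\Sigma\to\emptyset$. It defines a bifunctor, cocontinuous in each variable,
$$*:(\DD\boxtimes\DD')\times\DD\to\DD,\qquad (U\boxtimes U')*Y=\langle U',Y\rangle\otimes_\kk U.$$
Let $Q:S^n\to\Sigma\sqcup\overline\Sigma$ be the manifold $\Pi_\Sigma$ with its incoming copy of $\Sigma$ declared outgoing, and put $q=\ZZ(Q)$. The diffeomorphism $\Pi_\Sigma\simeq(\id_\Sigma\sqcup\,\mathrm{ev})\circ(Q\sqcup\id_\Sigma)$ gives a natural isomorphism
\begin{equation}\label{Eq_Action}
A\act Y\simeq q(A)*Y.
\end{equation}
As $Q$ is two-sided, $q$ has a cocontinuous right adjoint $q^R$.

Pure tensors generate $\DD\boxtimes\DD'$ under colimits, so there is an epimorphism
$$e:E=\bigoplus_jU_j\boxtimes U_j'\longrightarrow q(\one).$$
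Then $q^R(e)$ is an epimorphism. Let $f:A\to\one$ be its pullback along the unit $\one\to q^Rq(\one)$. It is an epimorphism because $\EE$ is abelian. By adjunction, $q(f)=e\circ g$ for some $g:q(A)\to E$.

Now let $p:X\to Y$ be an epimorphism. Each $\langle U_j',p\rangle$ is a surjection of vector spaces, so $E*p$ has a section $h$. Put $t=(e*X)\circ h\circ(g*Y)$. Then
$$(q(\one)*p)\circ t=(e*Y)\circ(E*p)\circ h\circ(g*Y)=q(f)*Y.$$
Under \eqref{Eq_Action}, this reads $p\circ t=f\act Y$.
\end{proof}

\subsection{The surgery operator}
We now take $\Sigma=S^{a-1}\times S^{b-1}$, which is connected as $a,b\geq2$. For $n=2$ it is the torus.

\begin{definition}
Let $B$ be a small $(b+1)$-ball in the interior of $S^{b-1}\times[0,1]^2$. We denote by $\Omega:\id_\Sigma\Rightarrow\id_\Sigma$ the result of surgery on $\Sigma\times[0,1]^2$ along $S^{a-1}\times B$.

We denote by $T:S^n\to\Sigma$ the complement of a ball in $S^{a-1}\times\D^b$.
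\end{definition}

\begin{lemma}\label{Lem_Omega}
The following hold in $\Cob^\partial_{n+1+1}$.
\begin{enumerate}
\item[(1)] $\Omega\circ\Omega=\Omega\#(S^a\times S^b)$.
\item[(2)] $\Omega\circ_h\id_{\Pi_\Sigma}=\id_{\Pi_\Sigma}\circ_h(\id\sqcup\,\Omega)$.
\item[(3)] The identity of $\id_{S^n}$ factors through $\id_{\overline T}\circ_h\,\Omega\circ_h\id_T$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The left side is the result of surgery along $S^{a-1}\times B$ and $S^{a-1}\times B'$, for disjoint balls $B,B'$. We may assume that $B'$ is a small ball in an outer collar $[1,2]\times S^b$ of $B$. After the first surgery we see the region
$$(\D^a\times S^b)\cup(S^{a-1}\times[1,2]\times S^b),$$
which is the product of a disk of radius 2 in $\mathbb R^a$ with $S^b$. In it, $S^{a-1}\times B'$ is a round sphere of $\mathbb R^a\times\{0\}$, with its standard framing, inside a chart $\mathbb R^a\times\mathbb R^b$. Surgery on this sphere is connected sum with $S^a\times S^b$.

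(2) Both sides are obtained from $\Pi_\Sigma\times[0,1]$ by one surgery. Choose $B$ and the ball removed in $\Pi_\Sigma$ to have disjoint projections to $S^{b-1}$. Translation from one copy of $\Sigma$ to the other is then an isotopy between the two framed spheres.

(3) The 1-morphism $\overline T\circ T$ is $S^{a-1}\times S^b$ with two balls removed, that is, $\id_{S^n}\#(S^{a-1}\times S^b)$. Let $u:\id_{S^n}\Rightarrow\overline T\circ T$ be the boundary connected sum of the identity 2-morphism, along its target, with $S^{a-1}\times\D^{b+1}$. It is two-sided, and its double is
$$u^\dagger\circ u=\id_{\id_{S^n}}\#(S^{a-1}\times S^{b+1}).$$
Inserting $\id_{\overline T}\circ_h\,\Omega\circ_h\id_T$ between $u$ and $u^\dagger$ performs surgery on the summand, along the product of $S^{a-1}$ with a ball in $S^{b+1}$. This turns the summand into
$$(S^{a-1}\times\D^{b+1})\cup(\D^a\times S^b)=\partial(\D^a\times\D^{b+1})=S^{n+2}.$$
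So the composite is the identity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm_Stable}]
Any component of $M$ contains a copy of $S^n\times[0,1]$ surrounding a ball. Thus $\ZZ(\id_M\#(S^a\times S^b))$ is obtained by whiskering the operator $\sigma$ of $\EE$, and it suffices to show that this operator is invertible. By naturality, $\sigma$ vanishes on the kernel and on the cokernel of any of its components. It is therefore enough to prove:
\begin{center}
if $K\in\EE$ satisfies $\sigma_K=0$, then $K=0$.
\end{center}

Let $\omega=\ZZ(\Omega)$, a natural endomorphism of the identity of $\ZZ(\Sigma)$. Parts (1) and (2) of Lemma \ref{Lem_Omega} say that
$$\omega^2=\sigma\omega\qquad\text{and}\qquad\omega_{A\act Y}=A\act\omega_Y.$$
Put $X=\ZZ(T)(K)$. By \eqref{Eq_Slide} we have $\sigma_X=0$, so $\omega_X^2=0$. Factor $\omega_X=i\circ p$ through its image $Y$, with $p$ an epimorphism and $i$ a monomorphism. By naturality $i\circ\omega_Y\circ p=\omega_X^2=0$, so $\omega_Y=0$.

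Lemma \ref{Lem_Lift} provides an epimorphism $f:A\to\one$ and a map $t:A\act Y\to X$ with $p\circ t=f\act Y$. Then
$$i\circ(f\act Y)=\omega_X\circ t=t\circ\omega_{A\act Y}=t\circ(A\act\omega_Y)=0.$$
The action is cocontinuous, so $f\act Y$ is an epimorphism. Hence $i=0$ and $\omega_X=0$. By part (3) of Lemma \ref{Lem_Omega}, $\id_K$ factors through $\ZZ(\overline T)(\omega_X)=0$. So $K=0$.
\end{proof}

\subsection{Smooth structures}
In the next two statements, $\ZZ$ has values in $\Prl_\kk$ and may be two-sided, non-compact, or defined on all cobordisms.

\begin{corollary}\label{Cor_Stable}
Let $W,W':M\Rightarrow M'$ be connected 2-morphisms on which $\ZZ$ is defined. If they become equal after connected sum with the same finite collection of manifolds $S^a\times S^b$ with $a,b\geq2$, then $\ZZ(W)=\ZZ(W')$.
\end{corollary}
\begin{proof}
If $M\neq\emptyset$, then $W\#N=W\circ(\id_M\#N)$, and we cancel the second factor using Theorem \ref{Thm_Stable}. The case $M'\neq\emptyset$ is symmetric. If both are empty, then $\ZZ$ is defined on all cobordisms, and we first remove a ball from $W$ and $W'$.
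\end{proof}

\begin{corollary}\label{Cor_Exotic}
Let $n=2$, and let $N,N'$ be compact connected oriented smooth 4-manifolds related by an orientation-preserving homeomorphism. There is a diffeomorphism $\partial N\simeq\partial N'$, independent of $\ZZ$, with the following property. Remove the same number of balls from $N$ and $N'$, and use this diffeomorphism to view the results as cobordisms with the same source and target. Then $\ZZ$ takes the same value on both whenever it is defined on them.
\end{corollary}
\begin{proof}
By Gompf's theorem \cite{Gom}, $N$ and $N'$ become diffeomorphic, preserving orientations, after connected sum with enough copies of $S^2\times S^2$. Identify the boundaries using this diffeomorphism, isotope it to match the removed balls, and apply Corollary \ref{Cor_Stable}.
\end{proof}

\subsection{Rings and derived categories}
Let $R$ be a commutative ring. We write $\Bimod_R$ for the bicategory of small $R$-linear categories and bimodules. Its connective derived version $\mathrm{DBimod}^{\geq0}_R$ has as objects the small dg categories whose Hom complexes are non-negatively graded chain complexes of projective $R$-modules. Its Hom categories are the derived categories of bimodules with no homology in negative degrees, and composition is the derived tensor product.

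\begin{corollary}\label{Cor_Derived}
Theorem \ref{Thm_Stable} and Corollaries \ref{Cor_Stable} and \ref{Cor_Exotic} hold for theories with values in $\Bimod_R$ or in $\mathrm{DBimod}^{\geq0}_R$.
\end{corollary}
\begin{proof}
We treat the derived case; for the other, omit the homology. Let $\mathcal A=\ZZ(S^n)$. As before, it suffices to show that the endomorphism $\sigma$ of the diagonal bimodule of $\mathcal A$ is invertible. On homology it is multiplication by the central elements $t_x=\sigma(\id_x)$ of the algebras $A_x=H_0\mathcal A(x,x)$. We must show that each $t_x$ is a unit.

Let $R\to\kappa$ be a homomorphism to a field. On connective complexes, $H_0$ takes derived tensor products to ordinary ones. Hence $H_0(-)\otimes_R\kappa$ is a symmetric monoidal 2-functor to $\Bimod_\kappa$. Applying Theorem \ref{Thm_Stable} to its composite with $\ZZ$ gives $(A_x/t_xA_x)\otimes_R\kappa=0$.

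If $A_x/t_xA_x$ were non-zero, it would have a simple module. The center $\kappa$ of the endomorphism ring of this module is a field over $R$, and the module is then a non-zero module over $(A_x/t_xA_x)\otimes_R\kappa$. This is a contradiction.
\end{proof}

\begin{remark}
Nothing is gained by letting the $k$-handle raise homological degree by some integer $c_k$. Suppose $\ZZ(S^n)\neq0$. Handle cancellation gives $c_k+c_{k+1}=0$. For $k=1,2$, a trivially attached $k$-handle on $\id_{S^n}$ has a left inverse. It therefore embeds $H_0\mathcal A\neq0$ in the degree $c_k$ homology of a connective bimodule. So $c_1,c_2\geq0$, and all $c_k$ vanish.
\end{remark}

\section{The category of the sphere}\label{Sec_Sphere}
From now on, $\kk$ is algebraically closed and $\ZZ$ has values in $\Bimod_\kk$. Each $\ZZ(\Sigma)$ is thus generated by compact projective objects. The external product of presheaves over a field is exact in each variable, and $\Pi$ and $\Pi_\Sigma$ are two-sided. Hence $\otimes$ and $\act$ are exact in each variable, and take pairs of compact projectives to compact projectives.

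We write
$$m=\ZZ(\Pi):\EE\boxtimes\EE\to\EE,\qquad r=\ZZ(\overline\Pi).$$
Lemma \ref{Lem_Adj} gives adjunctions $m\dashv r$ and $r\dashv m$, whose units and counits we denote by $(\eta,\varepsilon)$ and $(\eta',\varepsilon')$ respectively. As $m$ is symmetric monoidal, its right adjoint $r$ is lax symmetric monoidal. So
$$C:=r(\one)\in\EE\boxtimes\EE\qquad\text{and}\qquad L:=m(C)\in\EE$$
are commutative algebras.

\subsection{Separability}
Recall that an algebra is \textbf{separable} if its multiplication has a bimodule section. We will deduce the separability of $L$ from Theorem \ref{Thm_Stable}. The first part of the next lemma is the analogue of the invertibility of the Frobeniusators of \cite{BDSV}. The passage from a two-sided adjoint to a separable algebra is in the spirit of \cite{San}.

\begin{lemma}\label{Lem_Pants}
\begin{enumerate}
\item[(1)] The mate of the associator,
\begin{multline*}
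(\id\sqcup\,\Pi)\circ(\overline\Pi\sqcup\id)\overset{\eta_\Pi}{\Longrightarrow}
\overline\Pi\circ\Pi\circ(\id\sqcup\,\Pi)\circ(\overline\Pi\sqcup\id)\\
\simeq\overline\Pi\circ\Pi\circ(\Pi\sqcup\id)\circ(\overline\Pi\sqcup\id)
\overset{\varepsilon_\Pi}{\Longrightarrow}\overline\Pi\circ\Pi,
\end{multline*}
is a cylinder. So is the analogous mate with left and right exchanged.
\item[(2)] $\varepsilon_\Pi\circ\eta_{\overline\Pi}=\id_{\id_{S^n}}\#(S^2\times S^n)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The cobordism $\Pi$ has one 1-handle. By Lemma \ref{Lem_Adj}(3), the mate is a 1-handle followed by a 2-handle. The intermediate manifold is $\overline\Pi\circ\Pi_3\circ(\overline\Pi\sqcup\id)$, where $\Pi_3$ is $\D^{n+1}$ with three aligned balls removed.

The belt sphere of the 1-handle consists of a disk in the outgoing copy of $\overline\Pi$, and of the disk in $\Pi_3$ separating the first ball from the other two. The attaching circle of the 2-handle consists of an arc in the incoming copy of $\overline\Pi$, and of the segment in $\Pi_3$ joining the first two balls. They meet transversely in one point, so the handles cancel \cite[Thm. 5.4]{Mil}.

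(2) The 2-morphism $\eta_{\overline\Pi}$ attaches an $n$-handle to $S^n\times[0,1]$ along an equator $S^{n-1}$ with its standard framing. It is therefore the boundary connected sum of the identity with $S^n\times\D^2$. As $\varepsilon_\Pi=\eta_{\overline\Pi}^\dagger$, the composite is its double.
\end{proof}

For $V\in\EE\boxtimes\EE$ and $Y\in\EE$, let
$$\pi_{V,Y}:V\otimes r(Y)\to r(m(V)\otimes Y)$$
be the projection morphism. It is adjoint to $m(V)\otimes\varepsilon_Y$ under $m\dashv r$.

\begin{lemma}\label{Lem_Projection}
The morphism $\pi_{V,Y}$ is invertible, and
\begin{equation}\label{Eq_Linear}
\eta'_{m(V)\otimes Y}=m(\pi_{V,Y})\circ(m(V)\otimes\eta'_Y).
\end{equation}
\end{lemma}
\begin{proof}
Suppose first that $V=X\boxtimes\one$ or $V=\one\boxtimes X$. Then, up to the symmetry of $\EE$, the map $\pi_{V,Y}$ is a component of $\ZZ(W)$, for one of the mates $W$ of Lemma \ref{Lem_Pants}(1). As $W$ is a cylinder, it is invertible with inverse $W^\dagger$. By Lemma \ref{Lem_Adj}(1), reflecting the definition of $W$ gives
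$$\pi_{V,Y}^{-1}=\varepsilon'_{V\otimes r(Y)}\circ r(m(V)\otimes\eta'_Y).$$
So $\pi_{V,Y}^{-1}$ is adjoint to $m(V)\otimes\eta'_Y$ under $r\dashv m$. This means $m(\pi_{V,Y}^{-1})\circ\eta'_{m(V)\otimes Y}=m(V)\otimes\eta'_Y$, which is \eqref{Eq_Linear}.

Both assertions are stable under tensor products in $V$, because
$$\pi_{V\otimes V',Y}=\pi_{V,m(V')\otimes Y}\circ(V\otimes\pi_{V',Y}).$$
They are stable under colimits in $V$, because all the functors involved are cocontinuous. Hence they hold for all $V$.
\end{proof}

\begin{proposition}\label{Prop_Separable}
The algebras $C$ and $L$ are separable.
\end{proposition}
\begin{proof}
The isomorphism $\pi_{C,\one}:C\otimes C\to r(L)$ is the composite of $\eta_C\otimes C$ with the lax structure of $r$, so it is an isomorphism of algebras. By the triangle identity, the multiplication of $C$ is
\begin{equation}\label{Eq_Mult}
\mu_C=r(\varepsilon_\one)\circ\pi_{C,\one}.
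\end{equation}
Here $\varepsilon_\one:L\to\one$ is an algebra map. Put $\delta=\eta'_\one:\one\to L$. Using \eqref{Eq_Mult}, then \eqref{Eq_Linear} with $V=C$ and $Y=\one$, and then the naturality of $\eta'$, we get
$$\mu_L\circ(L\otimes\delta)=mr(\varepsilon_\one)\circ m(\pi_{C,\one})\circ(L\otimes\delta)=mr(\varepsilon_\one)\circ\eta'_L=\delta\circ\varepsilon_\one.$$
So $\delta$ is $L$-linear, when $L$ acts on $\one$ through $\varepsilon_\one$.

By Lemma \ref{Lem_Pants}(2), $\varepsilon_\one\circ\delta$ is the stabilization operator $\sigma_\one$ for $S^2\times S^n$. It is invertible by Theorem \ref{Thm_Stable}. Thus $\delta\circ\sigma_\one^{-1}$ is an $L$-linear section of $\varepsilon_\one$. Its image under $r$ is an $r(L)$-linear section of $r(\varepsilon_\one)$. By \eqref{Eq_Mult}, $\mu_C$ has a $(C\otimes C)$-linear section. So $C$ is separable, and so is its image $L$ under the monoidal functor $m$.
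\end{proof}

\subsection{Finiteness}
\begin{lemma}\label{Lem_Finite}
Let $\Sigma$ be connected, $\DD=\ZZ(\Sigma)$, and let $P\in\EE$ be compact projective.
\begin{enumerate}
\item[(1)] There are compact projectives $U,V\in\DD$ such that the functor $P\act-$ is a retract of $\Hom(V,-)\otimes_\kk U$. In particular, $P\act X$ is projective for every $X$.
\item[(2)] If $X\in\DD$ is compact projective, then the image of $\End(X)\to\End(P\act X)$ is finite-dimensional.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) We use the notation of Lemma \ref{Lem_Lift}. If $\DD$ is the category of presheaves on $\mathcal A$, then its dual $\DD'$ is the category of presheaves on $\mathcal A^{op}$, and pairing with the representable at $V\in\mathcal A$ is the functor $\Hom(V,-)$. The object $q(P)$ is compact projective, so it is a retract of a finite sum of representables. Now apply \eqref{Eq_Action}, and take for $U$ and $V$ the sums of the objects that occur.

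(2) By (1) there is a natural monomorphism $j:P\act X\to\Hom(V,X)\otimes_\kk U$. As $P\act X$ is compact, $j$ is an element of $\Hom(V,X)\otimes_\kk\Hom(P\act X,U)$. Let $H\subseteq\Hom(V,X)$ be the smallest subspace such that $j\in H\otimes_\kk\Hom(P\act X,U)$. It is finite-dimensional. For $g\in\End(X)$, naturality gives
$$(g_*\otimes U)\circ j=j\circ(P\act g).$$
So $g_*$ preserves $H$, and $P\act g$ is determined by the restriction of $g_*$ to $H$.
\end{proof}

A \textbf{finite symmetric tensor category} is meant in the sense of \cite{EGNO}: it is rigid, has a simple unit, and is equivalent to the finite-dimensional modules over a finite-dimensional algebra.

\begin{proposition}\label{Prop_Blocks}
We have $\EE\simeq\bigoplus_{i\in\Lambda}\mathrm{Ind}(\TT_i)$ for some finite symmetric tensor categories $\TT_i$.
\end{proposition}
\begin{proof}
Let $P\in\EE$ be compact projective. We apply Lemma \ref{Lem_Finite} with $\Sigma=S^n$, for which $\act$ is $\otimes$.

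\paragraph{$P$ is dualizable.} The functor $P\otimes-=m(P\boxtimes-)$ has right adjoint
$$[P,-]=(\Hom(P,-)\boxtimes\id)\circ r.$$
By Lemma \ref{Lem_Projection} for the objects $\one\boxtimes Y$, the canonical map $[P,\one]\otimes Y\to[P,Y]$ is invertible. So $P$ is dualizable. Its dual $P^\vee$ is a retract of $P^\vee\otimes P\otimes P^\vee$, hence is compact projective.

\paragraph{$P$ has finite length.} The map $g\mapsto P\otimes g$ is injective on $\End(P)$, since $g$ can be recovered from $g\otimes P^\vee\otimes P$ using the duality. So $\End(P)$ is finite-dimensional by Lemma \ref{Lem_Finite}(2). As this holds for all $P$, Hom spaces between compact projectives are finite-dimensional, and every compact projective is a finite sum of projective covers $P_X$ of simple objects $X$. It remains to see that $\Hom(P_X,P)\neq0$ for only finitely many $X$.

Such an $X$ is a subquotient of $P$. Let $J$ be the cokernel of the evaluation $P^\vee\otimes P\to\one$. The triangle identity gives $J\otimes P=0$, so $J\otimes X=0$ by exactness. Therefore $X$ is a quotient of $P^\vee\otimes P\otimes X$, and $P\otimes X\neq0$. By Lemma \ref{Lem_Finite}(1), $X$ is a quotient of the fixed compact projective $V$. This leaves finitely many possibilities.

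\paragraph{Objects of finite length are dualizable.} Such an object $X$ is the cokernel of a map $P_1\to P_0$ of compact projectives. By exactness of $\otimes$,
$$[X,Y]=\ker(P_0^\vee\otimes Y\to P_1^\vee\otimes Y)=\ker(P_0^\vee\to P_1^\vee)\otimes Y.$$
So $X$ is dualizable, and its dual has finite length. A product of two objects of finite length is a quotient of a compact projective, so it has finite length too.

\paragraph{The unit is semisimple.} We argue as in \cite[Prop. 1.17]{DM}. Let $X\subseteq\one$ have finite length, and put $J=\one/X$. The zero map $X\to\one\to J$ is the composite of the epimorphism $X\otimes\one\to X\otimes J$ and the monomorphism $X\otimes J\to\one\otimes J$. So $X\otimes J=0$. As $X^\vee$ is a retract of $X^\vee\otimes X\otimes X^\vee$, also $X^\vee\otimes J=0$. Hence
$$\Ext^1(J,X)=\Ext^1(X^\vee\otimes J,\one)=0,$$
and $X$ is a direct summand of $\one$. The unit is the sum of its subobjects of finite length. So $\one=\bigoplus_{i\in\Lambda}\one_i$, with $\one_i$ simple and $\one_i\otimes\one_j=0$ for $i\neq j$.

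\medskip
It follows that $\EE=\bigoplus_i\one_i\otimes\EE$. The objects of finite length in $\one_i\otimes\EE$ form a rigid category $\TT_i$, with simple unit and enough projectives. If $P\in\TT_i$ is a non-zero projective, then $P^\vee\otimes P\to\one_i$ is an epimorphism, so $P\otimes X\neq0$ for every simple $X\in\TT_i$. By Lemma \ref{Lem_Finite}(1) again, $\TT_i$ has finitely many simple objects.
\end{proof}

\subsection{Finite groups}
For a finite symmetric tensor category $\TT$, define $L_\TT=mr(\one)$ as above, with $m$ the tensor product and $r$ its right adjoint. This is the coend $\int^XX^\vee\otimes X$, the algebra of functions on Deligne's fundamental group of $\TT$ \cite[Section 8]{Del90}. Algebra maps $L_\TT\to\one$ correspond to tensor automorphisms of the identity functor. We will use the following results.
\begin{itemize}
\item In characteristic zero, $\TT$ admits a symmetric tensor functor to $\sVect$ \cite{Del02}.
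\item In characteristic $p>0$, suppose that all simple objects of $\TT$ are invertible. If $p>2$, then $\TT$ admits a symmetric tensor functor to $\sVect$ \cite{EG1}. If $p=2$, it admits one to the category $\mathcal V$ of finite-dimensional modules over the Hopf algebra $\kk[d]/(d^2)$, with $d$ primitive and $R$-matrix $1\otimes1+d\otimes d$ \cite{EG2}. These are special cases of the theorems of Etingof and Gelaki on categories with the Chevalley property.
\item A symmetric tensor functor $F:\TT\to\sVect$ identifies $\TT$ with the finite-dimensional super representations of the supergroup scheme $\operatorname{Spec}F(L_\TT)$ on which a distinguished element $z$ acts by the parity \cite[Section 8]{Del90}. The same holds with $\Vect$ and $z=1$.
\end{itemize}

\begin{proposition}\label{Prop_Groups}
If $L_\TT$ is separable, then $\mathrm{Ind}(\TT)\simeq\Rep(G,z)$ for a finite group $G$.
\end{proposition}
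\begin{proof}
It suffices to find a symmetric tensor functor $F$ to $\sVect$, or to $\Vect$ in characteristic 2. Indeed, $F(L_\TT)$ is then a separable supercommutative algebra. It has no non-zero nilpotent ideal, so it is purely even and is a finite product of copies of $\kk$. Its spectrum is therefore a finite group. This settles characteristic zero, and we now assume $p>0$.

Call a tensor functor $F:\TT\to\TT'$ surjective if every object is a subquotient of some $F(X)$. If $Y$ is a subquotient of $F(X)$, dinaturality shows that the image of $Y^\vee\otimes Y$ in $L_{\TT'}$ lies in that of $F(X)^\vee\otimes F(X)$. So for symmetric surjective $F$, the algebra $L_{\TT'}$ is a quotient of $F(L_\TT)$. It is thus separable, and we may replace $\TT$ by $\TT'$.

Write $L_\TT$ as a product of indecomposable algebras, and suppose that some factor $A$ is not $\one$. As $A$ is separable, every $A$-module is a retract of a free one. So the $A$-modules form a finite symmetric tensor category $\TT_A$, and the free module functor is surjective. By \cite[Lemma 6.2.4]{EGNO}, the Frobenius--Perron dimensions satisfy
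$$1\leq\FPdim(\TT_A)=\FPdim(\TT)/\FPdim(A)\leq\FPdim(\TT)/2.$$
After finitely many such replacements, $L_\TT$ is a product of copies of $\one$.

Let $X$ be simple. Then $X^\vee\boxtimes X$ is simple and maps non-trivially to $r(\one)$. Applying the exact functor $m$ embeds $X^\vee\otimes X$ in $L_\TT$. Since $\Hom(\one,X^\vee\otimes X)=\kk$, we get $X^\vee\otimes X\simeq\one$. So all simple objects are invertible, and \cite{EG1} concludes when $p>2$.

When $p=2$ we obtain a functor to $\mathcal V$. If it did not land in $\Vect$, its image would contain the regular module as a summand, so it would be surjective. The two-dimensional algebra $L_{\mathcal V}$ would then be $\one\times\one$, and the identity of $\mathcal V$ would have two tensor automorphisms. This is impossible, as the only group-like element of $\kk[d]/(d^2)$ is $1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm_Structure}]
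In the decomposition of Proposition \ref{Prop_Blocks}, we have $L_{\TT_i}=\one_i\otimes L$. This algebra is separable by Proposition \ref{Prop_Separable}, so Proposition \ref{Prop_Groups} describes $\EE$.

Let $\Sigma$ be connected. Then $\ZZ(\Sigma)=\bigoplus_i\DD_i$ with $\DD_i=\one_i\act\ZZ(\Sigma)$. Let $P$ be the projective cover of $\one_i$. For $X\in\DD_i$ there is a natural epimorphism $P\act X\to X$, so $P\act-$ is faithful on $\DD_i$. By Lemma \ref{Lem_Finite}, compact projectives of $\DD_i$ have finite-dimensional endomorphism algebras, and $\DD_i$ has finitely many simple objects. So $\DD_i$ is the category of modules over a finite-dimensional algebra.

By Lemma \ref{Lem_Finite}(1), its objects of finite length form an exact module category over $\TT_i$. As a monoidal category, $\TT_i$ consists of the finite-dimensional representations of $G_i$. By \cite[Section 4.1]{EO}, every exact module category over it is a finite sum of categories of modules over twisted group algebras $\kk^\psi[H]$, with $H\leq G_i$ and $\psi\in H^2(H,\kk^\times)$.

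In characteristic zero these algebras are semisimple. The case of disconnected $\Sigma$ follows by taking tensor products.
\end{proof}

\section{Classification of compact extensions}\label{Sec_Compact}
We recall the main theorem of \cite[Thm. 3.8]{Hai24}. Suppose we are given a symmetric monoidal 2-functor on closed $n$-manifolds, cobordisms and diffeomorphisms. Its extensions to $\Cob_{n+1+1}$ correspond bijectively to choices of values $Z_0,\dots,Z_{n+2}$ on the standard handles such that
\begin{itemize}
\item[(a)] $Z_k$ and $Z_{k+1}$ satisfy the handle cancellation relation in a ball, for $0\leq k\leq n+1$;
\item[(b)] $Z_k$ is invariant under reversal of the attaching sphere, for $1\leq k\leq n+1$.
\end{itemize}

\begin{theorem}\label{Thm_Compact}
A theory $\ZZ$ as in Theorem \ref{Thm_Structure} extends to $\Cob_{n+1+1}$ if and only if $\Lambda$ is finite and every $|G_i|$ is invertible in $\kk$. The extension is then unique. In characteristic zero, it exists if and only if $\ZZ(S^{n+1})$ is finite-dimensional.
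\end{theorem}
\begin{proof}
If $\ZZ$ extends, then Lemma \ref{Lem_Adj} applied to $\D^{n+1}:\emptyset\to S^n$ shows that $\Hom(\one,-)$ is cocontinuous. So $\Lambda$ is finite, and the trivial representation of each $G_i$ is projective. The latter means that $|G_i|$ is invertible in $\kk$.

Conversely, assume that every $|G_i|$ is invertible, so that $\EE$ is semisimple. Let $\lambda:\EE\to\Vect$ be the image of the disk $S^n\to\emptyset$, and put $V=\lambda(\one)=\ZZ(S^{n+1})$. Capping one leg of $\overline\Pi$ gives $(\id\boxtimes\lambda)\circ r\simeq\id$. By adjunction,
$$r(\one_i)=\bigoplus_X X\boxtimes X^\vee,$$
where $X$ runs over the simple objects of $\TT_i$. Hence $\lambda(\one_i)$ is one-dimensional, and $\lambda$ kills the other simple objects of $\TT_i$. In particular $\dim V=|\Lambda|$, which reduces the last assertion to the first.

Assume now that $\Lambda$ is finite, and consider
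$$\eta_{\one\boxtimes\one}:\one\boxtimes\one\to r(\one),\qquad\varepsilon'_{\one\boxtimes\one}:r(\one)\to\one\boxtimes\one.$$
The only simple summands common to the two sides are the objects $\one_i\boxtimes\one_i$, each with multiplicity one. Both maps are non-zero on each of them, by the triangle identities. Applying $\id\boxtimes\lambda$ gives maps $\one\otimes_\kk V\to\one$ and $\one\to\one\otimes_\kk V$, which therefore induce isomorphisms
$$\Theta:V\to\End(\one),\qquad\Theta':V^*\to\End(\one).$$
Geometrically, the first map is the 1-handle joining a ball to a disjoint copy of $S^{n+1}$. The second is the $(n+1)$-handle which splits such a copy off a ball.

The theory $\ZZ$ provides $Z_1,\dots,Z_{n+1}$. They satisfy (b), and (a) for $1\leq k\leq n$, because these relations hold in $\Cob^\partial_{n+1+1}$. We must choose $Z_0\in V$ and $Z_{n+2}\in V^*$ satisfying the two remaining cancellations. Bend the boundary of the ball so that it is outgoing. Up to the isomorphisms induced by diffeomorphisms, these two relations then prescribe the values of $\Theta(Z_0)$ and $\Theta'(Z_{n+2})$. Each has exactly one solution.

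By \cite[Thm. 3.8]{Hai24}, there is thus a unique theory on $\Cob_{n+1+1}$ which agrees with $\ZZ$ on cylinders and on the handles of index $1,\dots,n+1$. In a two-sided 2-morphism, all handles of index $0$ and $n+2$ can be cancelled \cite[Thm. 8.1]{Mil}. So this theory extends $\ZZ$.
\end{proof}

\begin{remark}
The obstruction in positive characteristic does occur. The representations of $\mathbb Z/p$ in characteristic $p$ give a 4-dimensional non-compact theory which is not compact \cite{CGHP,Hai25}. Theorem \ref{Thm_Stable} applies to it nonetheless.

The hypothesis $n\geq2$ is essential in Theorem \ref{Thm_Structure}. For $n=1$, the manifold appearing in Lemma \ref{Lem_Pants}(2) is $S^2\times S^1$, on which the non-semisimple 3-dimensional theories vanish.
\end{remark}

\end{document}
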